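\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}\newcommand{\T}{\mathbb{T}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\cA}{\mathcal{A}}\newcommand{\cJ}{\mathcal{J}}
\newcommand{\n}{\mathfrak{n}}\newcommand{\m}{\mathfrak{m}}\newcommand{\p}{\mathfrak{p}}
\newcommand{\Om}{\Omega^{\mathrm{can}}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ord}{ord}
\newtheorem{thm}{Theorem}[section]\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}\newtheorem{cor}[thm]{Corollary}
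\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Canonical periods of Hilbert modular forms\\ under base change of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Congruence numbers and Hida's canonical period}

In \cite{Hid81} Hida related the Petersson norm of a newform to its congruences
with other cusp forms. This leads to the following period. Let $F$ be a totally
real field and $f$ a normalized Hilbert newform over $F$ of parallel even weight
$k\ge2$, level $\n$ and trivial central character. Fix a prime $p$ and the ring of
integers $\cO$ of a large $p$-adic field. Let $T$ be the $\cO$-algebra generated by
all Hecke operators on the cusp forms of this weight, level and central character,
and let $\lambda_f:T\to\cO$ be the character attached to $f$. If $\eta_f$ generates
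$\lambda_f(\mathrm{Ann}(\ker\lambda_f))$, the \emph{canonical period} is
$$\Om_f=\frac{\langle f,f\rangle}{\eta_f}.$$
The Petersson product is taken over the Hilbert modular variety of level $\n$ for
$\PGL_2$, with the measure $\prod y^{-2}dx\,dy$, and is not divided by the volume.

Tilouine and Urban \cite{TU} proved an integral relation between the Betti periods
of an elliptic newform and those of its base change to a real quadratic field, and
conjectured one in higher degree. Urban \cite{Urb} formulated related conjectures
for abelian extensions of a totally real field. Lv and Xie \cite{LX} compared the
canonical periods of an ordinary Hilbert newform and of its quadratic base change,
by means of the anticyclotomic main conjecture. Both \cite{TU} and \cite{LX} use the
non-vanishing modulo $p$ of anticyclotomic twists of self-dual $L$-values. This is
not available in higher degree, because the twist of $f$ by a character of order
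greater than $2$ is in general not self-dual.

\subsection{Comparison of periods in arbitrary degree}

Let $F'/F$ be a finite extension of totally real fields, and let $f'$ be the base
change of $f$ to $F'$. For $[F':F]=2$ the following is \cite[Conjecture 1.1]{LX}.

\begin{conj}\label{conj}
The quotient $\Om_{f'}/(\Om_f)^{[F':F]}$ is a $p$-adic unit.
\end{conj}

We prove it at ordinary primes, over every base field and in every degree. Write
$\rho_f$ for the Galois representation of $f$, $\bar\rho$ for its reduction, and
$f_L$ for the base change of $f$ to a field $L$.

\begin{thm}\label{main}
Let $F'/F$ be a finite extension of totally real fields with Galois closure $M$,
and let $p\ge5$ be unramified in $F'$. Let $f$ be as above, of level prime to $p$
and ordinary at every prime above $p$. Suppose that $f'=f_{F'}$ and $f_M$ exist,
and that
\begin{enumerate}
\item $\bar\rho|_{G_M}$ is absolutely irreducible;
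\item if $k=2$, then $a_v(f_M)^2-1$ is a $p$-adic unit for every place $v\mid p$ of $M$.
\end{enumerate}
Then $\Om_{f'}=(\Om_f)^{[F':F]}$ up to a $p$-adic unit.
\end{thm}

The base changes exist whenever $M/F$ is solvable, by cyclic base change and
descent (\cite{Lgl}, \cite[\S1]{BGHT}). Even for quadratic extensions the theorem
is stronger than \cite[Theorem 1.2]{LX}. It does not ask $\rho_f$ to be a minimal
lifting, it imposes nothing at the primes dividing the level, and it needs no
auxiliary prime when $[F:\Q]$ is odd. The bound $p\ge\max(k+2,7)$ becomes $p\ge5$,
and irreducibility is required over $F'$ only, not over $F'(\zeta_p)$. Ordinarity
and condition 2 are kept. In particular Conjecture \ref{conj} is not proved here at
non-ordinary primes.

The theorem comes from a simultaneous non-vanishing result. Let $\kappa$ be the
character of an imaginary quadratic field $K_0$. For a finite order character
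$\chi$ of $G_F$ and a finite set $\Sigma$ of rational primes put
$$\cL^\Sigma(f,\chi)=\Big(\frac{(k-2)!}{(2\pi i)^{k-1}}\Big)^{2[F:\Q]}
\frac{L^\Sigma(k-1,f\otimes\chi)\,L^\Sigma(k-1,f\otimes\chi\kappa)}{\Om_f},$$
where the Euler factors above $\Sigma$ are omitted.

\begin{thm}\label{small}
Under the hypotheses of Theorem \ref{main} there are a field $K_0$ and a sequence
of pairs $(\chi_\nu,\Sigma_\nu)$ with the following property. For every field
$F\subseteq L\subseteq M$ such that $f_L$ exists, and every character $\xi$ of
$\Gal(M/L)$, the $p$-adic valuation of $\cL^{\Sigma_\nu}(f_L,\xi\chi_\nu)$ is
non-negative and tends to $0$.
\end{thm}

Our strategy is to follow Klingen Eisenstein series along the tower of groups
$U(n,n)$. Let $\mu_n$ be the least valuation of their Fourier coefficients. The
valuation of the $L$-value is at most $\mu_1$. For some large $N$ we show that
$\mu_N=0$, because theta series separate points in characteristic $p$. If
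$\mu_{n-1}>\mu_n$, a series on $U(n,n)$ is congruent to a cusp form, and this
produces Selmer classes. Finally, twisting by suitable Dirichlet characters of
order $p^\nu$ makes all the Selmer groups small at once.

Several of these ideas have well-known sources. Eisenstein congruences go back to
Ribet \cite{Rib}, and were used on $U(2,2)$ by Skinner and Urban \cite{SU} and Wan
\cite{Wan}. Our treatment of the Galois algebra is modelled on \cite{BC}. The tower
imitates that of Rallis \cite{Ral}, and the link between pullbacks and theta series
is as in B\"ocherer \cite{Boe}. Tamely ramified characters of $p$-power order are
used as in \cite{MR,Kur,KN}, with a limiting argument of Taylor--Wiles type.

Section \ref{s:forms} concerns integral forms on unitary groups. In Section
\ref{s:eis} we construct the Eisenstein series and prove that $\mu_N=0$. Section
\ref{s:sel} treats Selmer groups, and the two theorems are proved in Section
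\ref{s:end}.

\subsection*{Notations}

We fix an isomorphism $\mathbb C\cong\overline\Q_p$, with valuation $v_p$ and
valuation ring $R$. We write $x\doteq y$ if $x\in R^\times y$. The ring
$\cO\subset R$ has uniformizer $\varpi$ and residue field $\F$. It is taken large
enough for all data that do not depend on $\nu$.

The residue field at a place $v$ has $q_v$ elements, and $v\mid\Sigma$ means that
$v$ lies above a prime of $\Sigma$. Frobenius elements are geometric and correspond
to uniformizers. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$,
and $\det\rho_f=\epsilon^{1-k}$. At a place above $p$ the representation $\bar\rho$
has an unramified line $\bar\rho^+$, with quotient $\bar\rho^-$ \cite{Wil}. The
character $\bar\rho^-$ is ramified, since $k-1$ is odd and $p$ is unramified in $F$.

\section{Automorphic forms on unitary groups}\label{s:forms}

Until the end of \S\ref{ss:cong} we work over a single totally real field $F$, of
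degree $d$. We assume that $p\ge5$ is unramified in $F$, that $f$ is ordinary of
level prime to $p$, and that

\smallskip
(PO) if $k=2$, then $a_\p(f)^2-1$ is a unit for all $\p\mid p$.
\smallskip

\noindent Let $K=FK_0$, with $p$ split in $K_0$. We assume that $K/F$ ramifies at
some finite place and that $\bar\rho|_{G_K}$ is absolutely irreducible. Fix a finite
set $S$ of primes different from $p$. It contains the divisors of
$2\,\mathrm N\n\,\mathrm{disc}(K)$, and the primes above $S$ generate the class
group of $K$. The letter $\Sigma$ denotes a finite set of primes with
$S\subseteq\Sigma$ and $p\notin\Sigma$.

\subsection{Integral forms}

Let $G_n$ be the unitary group over $F$ of
$\left(\begin{smallmatrix}0&-1_n\\1_n&0\end{smallmatrix}\right)$. Let $P_n$ be its
Siegel parabolic subgroup, and $m(A)=\mathrm{diag}(A,A^{*-1})$. Write $\A^p$ for the
finite adeles of $F$ away from $p$, $\cO_{(p)}=\cO_F\otimes\Z_{(p)}$, and
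$\mathfrak H_n$ for the product of $d$ Hermitian upper half spaces. For $\gamma$
with bottom row $(C\ D)$ put
$J(\gamma,Z)=\prod_\sigma\det(\gamma^\sigma)^{-1}\det(C^\sigma Z_\sigma+D^\sigma)^2$,
where $\sigma$ extends a fixed embedding of $K_0$.

A level is a neat open compact subgroup $U\subset G_n(\A^p)$ that equals
$G_n(\cO_{F_v})$ outside $\Sigma$. A form of even weight $j$ and level $U$ is a
function $\mathbf F$ on $\mathfrak H_n\times G_n(\A^p)/U$, holomorphic in $Z$ and at
the cusps, with $\mathbf F(\gamma Z,\gamma g)=J(\gamma,Z)^{j/2}\mathbf F(Z,g)$ for
$\gamma\in G_n(\cO_{(p)})$. Its Fourier coefficients $a(T,g)$ are indexed by
$p$-integral positive semi-definite Hermitian matrices, and
\begin{equation}\label{levi}
a(T,m(A)g)=\mathrm N_{K/\Q}(\det A)^{-j/2}a(A^*TA,g)\qquad(m(A)\in P_n(\cO_{(p)})).
\end{equation}
Let $v_p(\mathbf F)$ be the infimum of the valuations of all $a(T,g)$. We call
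$\mathbf F$ integral if $v_p(\mathbf F)\ge0$. Congruences of forms mean congruences
of all coefficients. By the choice of $S$ we have
$G_n(\A^p)=P_n(\cO_{(p)})G_n(F_\Sigma)U$, so only $g\in G_n(F_\Sigma)$ matter.

We use the following facts from \cite[Chapters 6, 7]{Lan13}. The double coset space
is the complex fibre of a smooth $R$-scheme $X_U$, a union of components of a PEL
moduli space. The determinant $\omega$ of the Hodge bundle is ample on the minimal
compactification $X_U^*$, and the integral forms of weight $j$ are the sections of
$\omega^{j/2}$. The infimum $v_p(\mathbf F)$ is attained. By the $q$-expansion
principle, integrality and congruences can be tested at one $g$ in each connected
component, hence at the elements $m(A)$ with $A\in\GL_n(K_\Sigma)$. The Hasse
invariant has weight $2(p-1)$ and all its expansions are $1$. The corresponding
facts for Hilbert modular forms show that translations and traces away from $p$
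preserve integrality and congruences.

\begin{lem}\label{lift}
Let $I\ni p$ be a principal ideal of $R$. Let $\mathbf F$ be integral of weight $j$,
with $a(T,g)\in I$ whenever $\det T=0$. Then $\mathbf F$ is congruent modulo $I$ to
a cusp form of the same level and of weight $j'\ge j$, with $j'\equiv j \bmod 2(p-1)$.
\end{lem}
\begin{proof}
Let $D$ be the boundary of a smooth projective toroidal compactification. The
hypothesis says that $\mathbf F\bmod I$ is a section of $\omega^{j/2}(-D)$. The
higher direct images of $\cO(-D)$ on $X_U^*$ vanish \cite[Theorem 8.6]{Lan17}. Hence
$H^1(\omega^{j'/2}(-D))=0$ for large $j'$, and the product of $\mathbf F\bmod I$
with a high power of the Hasse invariant lifts.
\end{proof}

\subsection{Hecke operators and Galois representations}

Let $w\nmid\Sigma$ be a place of $K$ that is split over $F$. It identifies the local
group with $\GL_{2n}(K_w)$. Let $T_{w,i}$ be the Hecke operator of
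$\mathrm{diag}(\varpi_w1_i,1_{2n-i})$. In weight $j$ put
$t_{w,i}=q_w^{i(j/2-n)}T_{w,i}$. If $w\mid p$ we use only $i\le n$.

\begin{lem}\label{hecke}
In weights $j\ge2n$ the operators $t_{w,i}$ preserve integrality. They preserve
congruences, modulo an ideal containing $p$, between integral forms whose weights
are at least $2n$ and congruent modulo $2(p-1)$.
\end{lem}
\begin{proof}
This is clear for $w\nmid p$. Let $w\mid p$ and $q=q_w$. The double coset has
representatives $\left(\begin{smallmatrix}A&B\\0&D\end{smallmatrix}\right)$ with
$\ord\det D=h$ and $\ord\det A=i-h$. For fixed $A,D$ there are $q^{(i-h)(n-h)}$
choices of $B$, and summing over them multiplies a Fourier coefficient by this
number or by $0$. Approximate $\mathrm{diag}(A,D)$ by a global element of the Levi
subgroup. Translation by it then becomes a re-indexing of the coefficients,
independent of $j$, times $q^{(2h-i)j/2}u^{j/2}$ with $u\in\Z_{(p)}^\times$. The
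total exponent of $q$ in $t_{w,i}$ is $h(j-n-i+h)$. It is $0$ for $h=0$ and positive
for $h>0$.
\end{proof}

\begin{prop}\label{galois}
Let $n\ge2$ and let $\pi$ be a cuspidal eigenform of weight $j\ge2n$. There is a
$2n$-dimensional representation $V_\pi$ of $G_K$, unramified outside
$\Sigma\cup\{p\}$, with the following properties.
\begin{enumerate}
\item At split $w\nmid\Sigma\cup\{p\}$, Frobenius has characteristic polynomial
$\sum_i(-1)^iq_w^{i(i-1)/2}t_{w,i}X^{2n-i}$. Its roots have complex absolute value
at least $q_w^{j/2-n}$.
\item If $w\mid p$ and $t_{w,1},\dots,t_{w,n}$ act by units, then $V_\pi|_{G_w}$ has
a crystalline subrepresentation $V^+_w$ with constituents
$\epsilon^{1-i}\mathrm{ur}(t_{w,i}/t_{w,i-1})$, $1\le i\le n$. Here
$\mathrm{ur}(x)$ is the unramified character sending Frobenius to $x$.
\end{enumerate}
\end{prop}
\begin{proof}
The form is cohomological and $K\supset K_0$. So \cite[Theorem 2.3.3]{ACC} gives,
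after a Tate twist, a representation with the stated polynomials. At $w\mid p$ it is
crystalline, its Frobenius polynomial is given by the same formula, and its
Hodge--Tate weights are $0,\dots,n-1,j-n,\dots,j-1$ at every embedding. The bound in
1 is the trivial bound for a unitary spherical representation. In 2 the Newton and
Hodge polygons agree up to abscissa $n$, and weak admissibility gives the
subrepresentation with its flag.
\end{proof}

\subsection{The linear form defined by the period}

Let $H_j$ be the module of Hilbert modular forms of weight $j$, level $\n$ and
trivial central character with coefficients in $\cO$. Choose $A_0\in H_b$ with
$A_0\equiv1\bmod p$, where $b$ is a positive multiple of $2(p-1)$. To find one, lift
a power of the Hasse invariant at a neat level and multiply its conjugates. Let
$\overline H$ be the union of the reductions modulo $\varpi$ of the $H_{k+bi}$,
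$i\ge0$, as a space of $q$-expansions. Put
$$\ell_f(G)=\langle G,f\rangle/\Om_f .$$

\begin{prop}\label{hida}
\begin{enumerate}
\item $\ell_f(H_k)=\cO$, and $\ell_f$ takes a unit value on a cusp form.
\item $\ell_f\bmod\varpi$ extends to a linear form $\bar\ell$ on $\overline H$ with
$\bar\ell\circ U_\p=a_\p(f)\bar\ell$ for all $\p\mid p$.
\item There are newforms $f^*\in H_{k^*}$ of arbitrarily large weight
$k^*\equiv k\bmod b$ such that $f^*\equiv f$ and, for a suitable generator
$\eta_{f^*}$, $\ell_{f^*}\equiv\bar\ell$ modulo $\varpi$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\m$ be the maximal ideal defined by $f$ in the algebra of Hecke operators prime
to $\n$. The modules $(H_j)_\m$ are cuspidal because $\bar\rho$ is irreducible. Let
$e_f$ be the idempotent of $f$. We have $xe_f\in T$ exactly when $\eta_f\mid x$. By
the duality between $T$ and integral cusp forms, this holds exactly when
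$x\langle G,f\rangle/\langle f,f\rangle\in\cO$ for all such forms $G$. This proves 1.

By Hida's control theorem (\cite[\S3]{Hid88}, \cite{Wil}), the rank of the ordinary
$\m$-part at level $\n p$ is the same for all weights $j=k+bi$. No form in it is new
at a prime $\p\mid p$. For $j>2$ this follows from ordinarity, and for $j=2$ from
(PO). Thus the rank of $(H_j)_\m$ is constant. Since $T_\p\equiv U_\p\bmod p$,
multiplication by a power of $A_0$ followed by projection is an isomorphism
$(H_k)_\m\to(H_j)_\m$ that preserves $q$-expansions modulo $\varpi$. This gives 2.

Choose a Hecke operator $t$ prime to $\n p$ that acts on $(H_k)_\m$ as $xe_f$, with
$x\ne0$. For $k^*=k+bp^i$ the above isomorphism commutes with $t$ modulo $p^i$. By
Hensel's lemma, for large $i$ the operator $t$ has a simple eigenvalue near $x$ on
$(H_{k^*})_\m$, whose right and left eigenvectors are close to $f$ and $\ell_f$.
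Simplicity forces the right eigenvector to be a multiple of a newform. This gives 3.
\end{proof}

The natural map $G_1\to\PGL_2$ lets us pull back $f^*$ to a form $\mathbf f$ on
$G_1$. Fix an integer $c$ whose set of prime divisors is $S$, so divisible that the
principal congruence subgroup $U^0\subset G_1(\A^p)$ of level $c$ is neat and maps
into the subgroup of level $\n$. For $U\subseteq U^0$ the space $X_U$ is a finite
cover of the Hilbert modular variety of level $\n$. It covers every component, since
$K/F$ ramifies at a finite place. We write $\Tr$ for any trace down to level $\n$.
Then $\ell_{f^*}(\Tr G)$ is the Petersson product of $G$ and $\mathbf f$ over $X_U$,
divided by $\Om_{f^*}$.

\section{Eisenstein series and $L$-values}\label{s:eis}

\begin{defn}
Let $\chi$ be a finite order character of $G_F$ unramified outside $\Sigma$, with
restriction $\chi_K$ to $G_K$. The pair $(\chi,\Sigma)$ is \emph{admissible} if the
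primes of $\Sigma\setminus S$ split completely in $K$ and

(A1) $\chi_K$ is non-trivial on $\cO_{K_w}^\times\cap(1+c\cO_{K_w})$ for every
$w\mid\Sigma$;

(A2) for $w\mid p$, no $\bar\chi\bar\epsilon^i$ is equal on $G_w$ to
$\bar\chi^{-1}$ or to $\bar\rho^-$.
\end{defn}

By (A2) the character $\chi^2\kappa^j$ is not congruent to a power of $\epsilon$.
The integrality theorem of Deligne and Ribet \cite{DR} and the functional equation
then show that $L^\Sigma(0,\chi^2\kappa)$ lies in $R$, as do the numbers
$$\Lambda(j)=\Big(\frac{(j-1)!}{(2\pi i)^j}\Big)^dL^\Sigma(j,\chi^2\kappa^j)\qquad(j\ge2).$$

\subsection{Passing to large weight}

\begin{prop}\label{RS}
Let $(\chi,\Sigma)$ be admissible. Then $\cL^\Sigma(f,\chi)\in R$ and
$\cL^\Sigma(f^*,\chi)\in\cL^\Sigma(f,\chi)R+\varpi R$.
\end{prop}
\begin{proof}
Let $\theta$ be the integral form of weight one with Dirichlet series
$L^\Sigma(s,\chi)L^\Sigma(s,\chi\kappa)$. Let $\mathfrak c$ be a common multiple of
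its level and $\n$, divisible exactly by the primes above $\Sigma$. For odd $j$ let
$E_j$ be the Eisenstein series of weight $j$ with Dirichlet series
$L^\Sigma(s,\chi^2\kappa)\zeta_F(s-j+1)$. Its constant terms at infinity are $0$ if
$j>1$ and $2^{-d}L^\Sigma(0,\chi^2\kappa)$ if $j=1$. So it is integral, and so is
its Fricke transform $E_j'$ at level $\mathfrak c$. The Rankin--Selberg formula
\cite[\S4]{Shi78} reads
$$\cL^\Sigma(f,\chi)\doteq\ell_f(\Tr(\theta E'_{k-1})),$$
and similarly for $f^*$. One factor $((k-2)!/(2\pi)^{k-1})^d$ comes from unfolding
and the other from the normalization of $E_{k-1}$. The remaining constants are roots
of unity and powers of $2$, $\mathrm{disc}(F)^{1/2}$ and
$\mathrm N\mathfrak c^{1/2}$. This proves the first claim. If $k>2$, then
$E_{k^*-1}\equiv E_{k-1}\bmod p$, and the second follows from Proposition \ref{hida}.

Let $k=2$. Then $E_{k^*-1}\equiv\prod_{\p\mid p}(1-V_\p)E_1$, where $V_\p$ is the
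usual right inverse of $U_\p$. The Fricke operator commutes with $V_\p$ up to a
unit. Put $B(G,H)=\bar\ell(\Tr(GH))\in R/\varpi$. Suppose that
$U_\p G=aG-eV_\p G$ and $U_\p H=a'H-e^{-1}V_\p H$, and put $\alpha=a_\p(f)$. The rule
$U_\p(G\cdot V_\p H)=U_\p G\cdot H$ gives
$$\alpha B(G,V_\p H)=aB(G,H)-eB(V_\p G,H),\qquad
\alpha B(V_\p G,H)=a'B(G,H)-e^{-1}B(G,V_\p H).$$
Hence $(\alpha^2-1)B(G,V_\p H)=(\alpha a-ea')B(G,H)$. By (PO), $B(G,V_\p H)$ is a
multiple of $B(G,H)$. The forms $\theta$ and $E_1'$ are $T_\p$-eigenforms of weight
one with inverse characters, so they satisfy the supposition. It persists after
applying $V_{\p'}$ with $\p'\neq\p$. Treating the primes one at a time finishes the
proof.
\end{proof}

\subsection{Siegel Eisenstein series}

Let $j>2m$ be even and let $\chi$ be unramified outside $\Sigma$. Denote by
$I_m(\chi)$ the module of smooth functions $\Phi:G_m(\A^p)\to R$, spherical outside
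$\Sigma$, with
$$\Phi(u\,m(A)g)=\chi_K(\det A)|\det A|_K^{j/2}\Phi(g)$$
for $u$ in the unipotent radical of $P_m$. Put
$$\cE(\Phi)(Z,g)=\prod_{i=0}^{m-1}\Lambda(j-i)
\sum_{\gamma\in P_m(\cO_{(p)})\backslash G_m(\cO_{(p)})}J(\gamma,Z)^{-j/2}\Phi(\gamma g).$$
The series converges absolutely to a form of weight $j$.

Let $\varphi$ be an $R$-valued Schwartz function on Hermitian matrices over
$K_\Sigma$. Let $\Phi_\varphi$ be the section supported in the big cell at $\Sigma$
whose restriction to that cell has Fourier transform $\varphi$. It is $R$-valued
since $p\notin\Sigma$. For $A\in\GL_m(K_\Sigma)$, the coefficient $a(T,m(A))$ of
$\cE(\Phi_\varphi)$ vanishes unless $T$ is definite, and then it equals
\begin{equation}\label{fourier}
u\,\chi_K(\det A)^{-1}|\det A|_K^{m-j/2}\varphi(A^*TA)\,\mathrm N(\det T)^{j-m}
\prod_{v\nmid\Sigma}D_v\big(T,\chi^2\kappa^m(v)q_v^{m-j}\big)
\end{equation}
(see \cite[\S\S13, 18, 19]{Shi97}). Here $u$ is a unit depending only on $m,j,K$, and
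$D_v(T,X)\in\Z[X]$ is the normalized Siegel series. By the formula in
\cite[Theorem 2.3]{FYZ}, $D_v$ vanishes unless $T$ is integral at $v$. It has degree
at most $\ord_v\det T$, depends only on the Hermitian lattice defined by $T$, and is
unchanged by adding a unimodular summand. For $m=1$ it is
$\sum_{i=0}^{\ord_vT}(\kappa(v)X)^i$.

\begin{lem}\label{siegel}
$\cE(\Phi)$ is integral. Let $\Sigma$ be fixed, $\Phi\in I_m(\chi)$ and
$\Phi'\in I_m(\chi')$. If $\chi\equiv\chi'$ and $\Phi\equiv\Phi'$ modulo an ideal,
then $\cE(\Phi)\equiv\cE(\Phi')$ modulo that ideal.
\end{lem}
\begin{proof}
Partition $P_m(F_\Sigma)\backslash G_m(F_\Sigma)$ into open compact sets, each
contained in a translate of the big cell. This reduces us to sections
$\Phi_\varphi$. For these we use \eqref{fourier}, the bound on the degree of $D_v$
at $v\mid p$, and the $q$-expansion principle.
\end{proof}

\subsection{The tower of Klingen Eisenstein series}

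Take $j=k^*>2n+2$. Embed $G_n\times G_1$ in $G_{n+1}$ compatibly with
$(Z,\tau)\mapsto\mathrm{diag}(Z,\tau)$. Let $\Phi\in I_{n+1}(\chi)$ be invariant
under $1\times U^0$. Applying $\ell_{f^*}\circ\Tr$ to the restriction of $\cE(\Phi)$
in the second variable gives an integral form $\cK_n(\Phi)$ on $G_n$. Define
$$\mu_n(\chi,\Sigma)=\inf_\Phi v_p(\cK_n(\Phi))\ge0 .$$

We recall the pullback formula (\cite[\S\S20--22]{Shi97}; see also
\cite[\S11.2]{SU}). Identify $P_{n+1}\backslash G_{n+1}$ with the variety of
Lagrangians, and let $W_1$ be the plane on which $G_1$ acts. The open orbit of
$G_n\times G_1$ consists of the $Y$ with $Y\cap W_1=0$, and $G_1$ acts freely on it.
Let $\delta$ be its standard representative. Up to a unit, $\cK_n(\Phi)$ is
\begin{equation}\label{pull}
\Big(\frac{\pi}{k^*-1}\Big)^d\ \frac{\prod_{i=0}^n\Lambda(k^*-i)}{\Om_{f^*}}
\end{equation}
times the holomorphic Eisenstein series attached to the section
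$g\mapsto\int\Phi(\delta(g,h^\natural))\,h\mathbf f\,dh$. For $n=1$ there is no
summation. Here $h$ runs over the finite adelic points of $G_1$, $\natural$ is
conjugation by $\mathrm{diag}(1,-1)$, $\Phi$ is extended spherically at $p$, and
$U^0G_1(\cO_F\otimes\Z_p)$ has volume $1$. The section is induced, without
normalization, from $\chi_K(\det)|\det|_K^{k^*/2}$ on $\GL_{n-1}(K)$ and the
representation of $G_1$ generated by $\mathbf f$. At $v\nmid\Sigma$ the local
integral is the spherical vector multiplied by
\begin{equation}\label{unram}
\frac{L_v(k^*-1,f^*\otimes\chi)L_v(k^*-1,f^*\otimes\chi\kappa)}
{L_v(k^*,\chi^2)L_v(k^*-1,\chi^2\kappa)} .
\end{equation}

In particular $\cK_n(\Phi)$ is an eigenform. Its Hecke polynomials, normalized as in
Proposition \ref{galois}, are those of
\begin{equation}\label{param}
\rho_{f^*}\oplus\bigoplus_{i=1}^{n-1}\chi\epsilon^{-i}\oplus
\bigoplus_{i=1}^{n-1}\chi^{-1}\epsilon^{i+1-k^*}.
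\end{equation}
For $w\mid p$ and $1\le i\le n$, the eigenvalue of $t_{w,i}$ is therefore
$a_w(f)\chi(w)^{i-1}$ modulo $\varpi$.

\begin{prop}\label{tower}
Let $(\chi,\Sigma)$ be admissible.
\begin{enumerate}
\item For $n\ge2$ the singular coefficients of $\cK_n(\Phi)$ have valuation at least
$\mu_{n-1}(\chi,\Sigma)$.
\item $v_p(\cL^\Sigma(f^*,\chi))\le\mu_1(\chi,\Sigma)$.
\item Let $(\chi',\Sigma')$ be admissible, with $\Sigma\subseteq\Sigma'$ and
$\chi'/\chi$ unramified above $\Sigma$. Suppose that $\chi'\equiv\chi\bmod x$, and put
$$P=\prod_{v\mid\Sigma'\setminus\Sigma}L_v(k^*-1,f^*\otimes\chi)^{-2}
\prod_{i=2}^nL_v(k^*-i,\chi^2)^{-1}.$$
If $\mu_n(\chi,\Sigma)+v_p(P)<v_p(x)$, then
$\mu_n(\chi',\Sigma')\le\mu_n(\chi,\Sigma)+v_p(P)$.
\end{enumerate}
\end{prop}
\begin{proof}
1. By \eqref{levi}, and after translating $\Phi$, it suffices to consider $a(T,1)$
for $T$ with zero first row and column. These coefficients are read off by letting
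the first diagonal entry of $Z$ tend to $i\infty$. In $\cE(\Phi)$ the limit may be
taken termwise, and only the cosets represented in the subgroup $G_n$ on the
remaining coordinates survive. The limit is $\Lambda(k^*-n)\cE(\Phi|_{G_n})$. Hence
the limit of $\cK_n(\Phi)$ is $\Lambda(k^*-n)\cK_{n-1}(\Phi|_{G_n})$, and
$\Lambda(k^*-n)\in R$.

2. Let $n=1$ and $v\mid\Sigma$. If $Y$ is outside the open orbit, then $Y\cap W_1$
contains a $K_w$-line for some $w\mid v$. Take an integral basis of $W_1$ adapted to
this line. For a unit $a\equiv1\bmod c$, the diagonal element of $U^0$ that scales
the line by $a$ fixes $Y$. It multiplies the value of $\Phi$ at $Y$ by
$\chi_K(a)^{\pm1}$. By (A1) this value is zero. So $\Phi$ has compact support in the
open orbit at $\Sigma$, and the integral over $G_1(F_\Sigma)$ is a finite $R$-linear
combination of translates of $\mathbf f$. The product of \eqref{pull} and all the
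factors \eqref{unram} is $\cL^\Sigma(f^*,\chi)$ up to a unit. So this number divides
every $\cK_1(\Phi)$.

3. Let $\Phi$ be a section for $(\chi,\Sigma)$. At each $v\mid\Sigma'\setminus\Sigma$,
restrict the spherical vector to those $Y$ whose reduction lies in the open orbit.
This gives a section $\Phi_1$ for $(\chi,\Sigma')$. It is invariant under the maximal
compact subgroup of $G_n\times G_1$ at $v$, and $\delta(1,h)$ lies in its support
only for integral $h$. So its local integral is the spherical vector itself. By
\eqref{pull} and \eqref{unram}, $\cK_n(\Phi_1)\doteq P\,\cK_n(\Phi)$.

The finite group $\Delta=\prod_vG_1(\cO_F/v)$ acts freely on the reduction of the
support. Restricting $\Phi_1$ to a fundamental domain, we write
$\Phi_1=\sum_{h\in\Delta}h\Phi_2$. The character $\chi'/\chi$ has $p$-power order, so
it is tame. Hence there is $\Phi_2'\in I_{n+1}(\chi')$, invariant under $U^0$ at
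$\Sigma$ and under the first congruence subgroups at the new places, with
$\Phi_2'\equiv\Phi_2\bmod x$. Then $\Phi'=\sum_hh\Phi_2'$ is $U^0$-invariant, and
$\cK_n(\Phi')\equiv\cK_n(\Phi_1)\bmod x$ by Lemma \ref{siegel}.
\end{proof}

\subsection{Non-vanishing at the top of the tower}

In this subsection $\Sigma=S$. For even $N$ and $\phi\in\mathcal S(K_S^N,R)$, the
Weil representation with trivial splitting character gives an integral theta series
$\theta_\phi$ of weight $N$ on $G_1$, with
\begin{equation}\label{theta}
\theta_\phi(\tau,m(a))=|a|_K^{N/2}\sum_{x\in\cO_K[1/S]^N}\phi(xa)
e^{2\pi i\Tr(x^*x\,\tau)}\qquad(a\in K_S^\times).
\end{equation}
Products and $G_1(F_S)$-translates of theta series are theta series.

\begin{lem}\label{separate}
Let $U\subseteq U^0$ be a level. The $U$-invariant theta series of positive weight
divisible by $b$ have no common zero on $X_U^*(\overline\F_p)$. For distinct
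$x,y\in X_U(\overline\F_p)$, one of them vanishes at $x$ and not at $y$.
\end{lem}
\begin{proof}
We use Mumford's theorem (\cite[\S6]{Mum}, \cite[\S10]{Tata}): if $8\mid e$, the
theta constants $\theta\left[\begin{smallmatrix}a/e\\0\end{smallmatrix}\right](eZ)$,
$a\in(\Z/e)^g$, define an immersion of the Siegel moduli scheme of genus $g$ and
level $(e,2e)$ into projective space over $\Z[1/e,\zeta_{2e}]$.

Let $X_\infty$ be the limit of the $X_U$ over all levels at $S$. The action of $G_1$
on $W_1^2$ gives a map $A\mapsto A^2$ from $X_\infty$ to the Siegel tower of genus
$4d$ with infinite level at $S$. It is injective on $\overline\F_p$-points. Indeed, a
quasi-isogeny $A_x^2\to A_y^2$ respecting the level structures commutes with
$M_2(\cO_K)$ on the $2$-adic Tate modules, so it comes from an $\cO_K$-linear one
$A_x\to A_y$.

Under this map the theta constants, for $e$ a square composed of primes in $S$, pull
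back to series $\theta_\phi$ with $N=2$, up to a factor independent of $\phi$. At a
finite level the common zero locus of these series is thus a divisor in the special
fibre, hence a union of components of that fibre. It is empty by \eqref{theta}.
Therefore the linear forms $\phi\mapsto\theta_\phi(\tilde x)$ at distinct points of
$X_\infty(\overline\F_p)$ are non-zero and not proportional.

Fix $\tilde x$ above $x$. The fibre above $y$ is compact and $\overline\F_p$ is
infinite. So some $\theta_\phi$ vanishes at $\tilde x$ and nowhere on that fibre.
Take a power of the product of its finitely many $U$-translates. The same
construction gives a series that does not vanish at a given cusp, since the constant
term there is the value at $0$ of a transform of $\phi$.
\end{proof}

\begin{thm}\label{top}
Let $(\chi,S)$ be admissible. There is $N\ge2$ such that $\mu_N(\chi,S)=0$ for every
$f^*$ with $k^*>2N+2$.
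\end{thm}
\begin{proof}
Let $\varphi_0$ be the characteristic function of the integers of $F_S$. Let
$E^{(j)}=\cE(\Phi_{\varphi_0})$ on $G_1$, in weight $j>2$ with $j\equiv k\bmod b$.
By \eqref{fourier} its reduction $E$ is independent of $j$ up to a scalar. It is
non-zero on each component: take for $T$ a high power of $c$. Fix a level
$U\subseteq U^0$ for these series. Its index in $U^0$ is prime to $p$.

Let $Y$ be the ordinary locus in the special fibre of $X_U^*$. It is affine. Put
$\cV_j=H^0(Y,\omega^{j/2})$, and identify weights modulo $b$ by the Hasse invariant.
Every element is the reduction of a form of large weight. So
$\ell=\bar\ell\circ\Tr$ is defined on $\cV_k$. Let $\Theta\subseteq\cV_0$ be spanned
by the theta series of Lemma \ref{separate}. We claim that
\begin{equation}\label{claim}\ell(\Theta E)\ne0.\end{equation}

Since the theta series have no common zero and $\omega$ is ample, $\Theta$ is a
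subring containing $1$ over which $\cV_0$ is finite. The map
$Y\to\operatorname{Spec}\Theta$ is injective away from the cusps. So it is a
universal homeomorphism after inverting some $h_0\in\Theta$ that is non-zero on every
component. It follows that $(h_0\cV_0)^Q\subseteq\Theta$ for every large power $Q$
of $p$.

Take the exponent of $Q$ sufficiently divisible. Then $Y$, its components and its
cusps are defined over $\F_Q$. Let $\mathsf V$ and $\mathsf U$ be the
$\overline\F_p$-linear extensions of the $Q$-th power map and of the corresponding
iterate of the Cartier operator. For the latter we use the Kodaira--Spencer
isomorphism $\omega\cong\Omega^d$ away from the cusps. On expansions,
$\mathsf U(\sum a_Tq^T)=\sum a_{QT}q^T$. Thus
$\mathsf U(\mathsf V(g)G)=g\,\mathsf U(G)$, and $\mathsf U$ is the reduction of the
Hecke operator $T(Q)$, which commutes with $\Tr$. By Proposition \ref{hida} and
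\eqref{fourier}, $\ell\circ\mathsf U$ and $\mathsf UE$ are non-zero multiples of
$\ell$ and $E$.

Suppose that \eqref{claim} fails. Let $\mathcal N$ be the largest $\cV_0$-submodule
of $\ker\ell$. It is stable under $\mathsf U$. Write $h_0^Q=\mathsf V(h_1)$. For all
$g\in\cV_0$ we have $\ell(\mathsf V(h_1g)E)=0$, hence $\ell(h_1gE)=0$. So
$\mathcal N$ contains $h_1E$ and is non-zero on each component.

Away from the cusps write $\mathcal N=\mathfrak a\,\omega^{k/2}$. On a smooth variety
the Cartier operator generates the dual of the Frobenius direct image. Stability under
$\mathsf U$ therefore gives $\mathfrak a\subseteq\mathsf V^i(\mathfrak a)\cO_Y$ for
all $i$. If $\mathfrak a$ vanished at a point, it would vanish there to arbitrarily
high order, and so on a whole component. Hence $\cV_k/\mathcal N$ is supported at the
cusps.

The cover of the variety of level $\n$ is tame away from the cusps. Indeed, the
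stabilizer of an ordinary point is a finite subgroup of $K'^\times/F^\times$ for a CM
quadratic extension $K'/F$. It has order prime to $p$, as $[F(\zeta_p):F]>2$. So
$\Tr\mathcal N$ contains all forms of level $\n$ that vanish to high order at the
cusps. In particular it contains $\mathsf V^i(G)$ for large $i$, where $G$ is the
reduction of any cusp form in $H_k$. As $G=\mathsf U^i\mathsf V^i(G)$, we get
$\bar\ell(G)=0$. This contradicts Proposition \ref{hida}(1) and proves \eqref{claim}.

Choose $N$ and $\phi$ with $\ell(\theta_\phi E)\ne0$. Let $\mathcal B$ be a small
open compact neighbourhood of $1_N$, and define
$$\varphi\begin{pmatrix}\beta&x\\x^*&t\end{pmatrix}
=1_{\mathcal B}(\beta)\,\phi(x)\,\varphi_0(t-x^*x).$$
For $\beta=1_N$ and integral $x$, the Siegel series of this matrix is that of
$t-x^*x$. Now restrict $\cE(\Phi_\varphi)$ to $G_N\times G_1$, and take its
coefficient at $(1_N,1)$ in the first variable. Comparing \eqref{fourier} and
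\eqref{theta} at the elements $m(a)$ shows that this coefficient is a unit times
$\theta_\phi E^{(k^*-N)}$. Let $\Phi$ be the average of $\Phi_\varphi$ over $U^0$. It
is integral, since the component of $U^0$ at $S$ has order prime to $p$. The
coefficient $a(1_N,1)$ of $\cK_N(\Phi)$ is then a unit.
\end{proof}

\section{Selmer groups and Eisenstein congruences}\label{s:sel}

Let $L$ be a number field and $W$ a Galois module with $G_w$-submodules $W_w^+$ for
$w\mid p$. Define
$$\Sel^\Sigma(L,W)=\ker\Big(H^1(G_{L,\Sigma\cup\{p\}},W)\to
\prod_{w\mid p}H^1(L_w,W/W_w^+)\Big).$$
Let $\zeta$ be a primitive $p^\nu$-th root of unity and
$\varepsilon_\nu=v_p(\zeta-1)$. A homomorphism $a:G_\Q\to\Z/p^\nu$ defines a
character $\psi=\zeta^a$. For $r\le p^\nu$ it also defines a character
$\Psi=(1+X)^a$ with values in $\Lambda_r=\F[X]/(X^r)$.

\subsection{Going down the tower}\label{ss:cong}

Fix an admissible pair $(\chi,S)$ with values in $\cO$. Consider the finitely many
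$G_K$-modules
\begin{equation}\label{modules}
\begin{aligned}
W&=\bar\rho\otimes\bar\chi^{-1}\bar\epsilon^i,&
W^+&=\bar\rho^+\otimes\bar\chi^{-1}\bar\epsilon^i,& e&=1;\\
W&=\bar\chi^{-2}\bar\epsilon^i,&W^+&=0,&e&=2.
\end{aligned}
\end{equation}

\begin{thm}\label{descent}
Fix $n\ge2$, a form $f^*$ with $k^*\ge4n$, and positive integers $s,t$. There is a
constant $C$ with the following property. Suppose that $(\chi\psi,\Sigma)$ is
admissible, that $\#\Sigma\le s$, and that $X^t$ kills
$\Sel^\Sigma(K,W\otimes\Lambda_r(\Psi^{-e}))$ for all $W$ in \eqref{modules} and all
$r\le p^\nu$. If $C\varepsilon_\nu<v_p(\varpi)$, then
$$\mu_{n-1}(\chi\psi,\Sigma)\le\mu_n(\chi\psi,\Sigma)+C\varepsilon_\nu .$$
\end{thm}
\begin{proof}
Let $\mathbf F$ be a scalar multiple of some $\cK_n(\Phi)$ with $v_p(\mathbf F)=0$.
Suppose that its singular coefficients lie in a proper principal ideal
$I\ni\varpi$. The image of $\cO[\zeta]$ in $R/I$ is $\Lambda=\Lambda_r$, where
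$X=\zeta-1$ and $r$ is least with $(\zeta-1)^r\in I$. By Proposition \ref{tower}(1)
it suffices to show that $r\le C$.

\emph{Step 1: the Galois algebra.} By Lemmas \ref{lift} and \ref{hecke}, the
eigenvalues of $\mathbf F$ define a homomorphism $\T\to\Lambda$. Here $\T$ is a local
factor of the reduced $\cO$-algebra generated by the $t_{w,i}$ on cusp forms of some
weight $j\ge4n$. Let $\cA$ be the image of $\T[G_K]$ in $\prod_\pi\End V_\pi$, where
$\pi$ runs over the eigensystems of $\T$. By Chebotarev's theorem and Amitsur's
formula, characteristic polynomials of elements of $\T[G_K]$ have coefficients in
$\T$. By \eqref{param} they specialize to those of the $\Lambda$-representation
$$\bar\rho\oplus\Xi\oplus\Xi',\qquad
\Xi=\bigoplus_{i=1}^{n-1}\bar\chi\Psi\bar\epsilon^{-i},\quad
\Xi'=\bigoplus_{i=1}^{n-1}\bar\chi^{-1}\Psi^{-1}\bar\epsilon^{\,i+1-k}.$$
Let $\sigma_1,\sigma_2,\dots$ be its distinct summands. By (A2) their reductions are
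distinct, and they are absolutely irreducible. So
$\Lambda[G_K]\to\prod_i\End\sigma_i$ is onto. Let $\cJ$ be the image of its kernel in
$\bar\cA=\cA\otimes_\T\Lambda$. The Cayley--Hamilton theorem gives $x^{2n}=0$ for
$x\in\cJ$.

Let $K_1$ be the fixed field cut out over $K$ by $\bar\rho,\bar\chi,\bar\epsilon$.
The image of $G_{K_1}$ in $\cA^\times$ is a pro-$p$ group, unramified outside
$\Sigma\cup\{p\}$. By class field theory its number of generators is bounded in
terms of $K_1$ and $s$.

We now use Shirshov's theorem \cite[\S4.2]{Row}. Suppose that an algebra with $g$
generators satisfies the standard identity of degree $4n$. If all words in the
generators are integral of degree $2n$, it is spanned by words of length bounded in
terms of $g$ and $n$. If all words have zero $2n$-th power, it is nilpotent of index
bounded in the same way. Thus $\bar\cA$ is spanned over $\Lambda$ by $C_1$ elements.
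The same holds for every $\Lambda$-submodule, since the ideals of $\Lambda$ are
principal. It follows that $\cJ^{C_2}=0$. The constants $C_1,C_2$ depend only on
$K_1,s,n$.

\emph{Step 2: a faithful module.} Let $e_0\in\cA$ lift the central idempotent of
$\cA/\mathrm{rad}\,\cA$ that corresponds to the constituents of $\Xi$. Put
$B=(1-e_0)\cA e_0$. For $w\mid p$, Proposition \ref{galois} shows that the residual
constituents of $V_w^+$ are $\bar\rho^+$ and those of $\Xi$. Those of
$V_\pi/V_w^+$ are then $\bar\rho^-$ and those of $\Xi'$. The two sets are disjoint,
by (A2) and the relations $\bar\rho^+\ne\bar\rho^-$,
$\bar\rho^+\bar\rho^-=\bar\epsilon^{1-k}$.

Suppose that $B$ acts by zero on some $V_\pi$. Then $e_0V_\pi$ is a subrepresentation
of dimension $n-1$, and it lies in $V_w^+$ for every $w\mid p$. All its Hodge--Tate
weights are at most $n-1$. Its determinant is an algebraic Hecke character, whose
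value at a Frobenius element at $v$ has absolute value at most $q_v^{(n-1)^2}$. This
contradicts Proposition \ref{galois}(1), since $j/2-n\ge n$. So $B$ is a faithful
$\T$-module. Therefore $\bar B=B\otimes_\T\Lambda=(1-e_0)\bar\cA e_0$ has zero
Fitting ideal over $\Lambda$.

\emph{Step 3: Selmer classes.} The image of $e_0$ in $\bar\cA/\cJ$ is central, so
$\bar B\subseteq\cJ$. The quotient $B_0=\bar B/(1-e_0)(\cJ\bar B+\bar B\cJ)e_0$ is a
bimodule over $\prod\End\sigma_i$. Hence
$$B_0=\bigoplus_{\sigma,\sigma'}\Hom(\sigma',\sigma)\otimes_\Lambda N_{\sigma,\sigma'},$$
where $\sigma'$ runs over the summands of $\Xi$ and $\sigma$ over the others. For
$u\in\Hom_\Lambda(N_{\sigma,\sigma'},\Lambda)$ let
$\beta:\Lambda[G_K]\to\Hom(\sigma',\sigma)$ send $x$ to the image of
$(1-e_0)xe_0$. Then $\beta(xy)=\sigma(x)\beta(y)+\beta(x)\sigma'(y)$. So $\beta$
defines a cohomology class in $\Hom(\sigma',\sigma)$, which is one of the modules
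$W\otimes\Lambda(\Psi^{-e})$. If the class is zero, then $\beta$ vanishes on
$\cJ\supseteq\bar B$, and so $u=0$.

To check the local condition at $w\mid p$, choose $x\in\cO[G_w]$ that acts by $1$ on
the residual constituents of $V_w^+$ and by $0$ on those of the quotient. The
elements $x^{p^i}$ converge in $\cA$ to a projector onto $V_w^+$ in each $V_\pi$. So
for $y=x^{p^i}$ with $i$ large we have $(1-y)gy=0$ in $\bar\cA$ for all $g\in G_w$.
Let $\sigma^-$ be $\bar\rho^-$ if $\sigma=\bar\rho$, and $\sigma$ otherwise. Then
$\sigma'(y)=1$ and $\sigma^-(y)=0$. Expanding $\beta((1-y)gy)=0$ gives
$$\beta(g)=\beta(y)\sigma'(g)-\sigma^-(g)\beta(y)\quad\text{in }\Hom(\sigma',\sigma^-).$$
Thus the class lies in the Selmer group.

It follows that $X^t$ kills each $N_{\sigma,\sigma'}$, so that
$X^t\bar B\subseteq\cJ\bar B+\bar B\cJ$. Iterating gives $X^{tC_2}\bar B=0$. Then
$X^{tC_1C_2}$ lies in the Fitting ideal of $\bar B$, which is zero. Hence
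$r\le tC_1C_2$.
\end{proof}

\subsection{Twists with small Selmer groups}\label{ss:twist}

We return to the setting of Theorem \ref{main}, and make the following choices in
order.

Choose $K_0$ split at $p$ and ramified at a prime not dividing
$p\,\mathrm N\n\,\mathrm{disc}(M)$. Choose a prime
$l^\dagger\nmid2p\,\mathrm N\n\,\mathrm{disc}(MK_0)$ that splits completely in $F$.
Let $\chi'$ be a quadratic character of $G_F$, unramified at $p$ and ramified at
exactly one place above $l^\dagger$. Take $S$ and $c$ that serve for all the forms
$f_L$ at once, with $\chi'$ unramified outside $S$. Let $M_1$ be the Galois closure
over $\Q$ of the field cut out over $MK_0$ by $\bar\rho,\bar\epsilon,\chi'$.

Let $\chi''$ be a product, over $l\in S$, of characters of the cyclotomic
$\Z_l$-extensions of $\Q$. Its order is prime to $p$. Put $\chi=\chi'\chi''$. We take
the factors of such large order that

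\smallskip
$(*)$\quad $\chi''^4$ is non-trivial on the intersection of $G_{M_1}$ with a
decomposition group at $p$, and on its intersection with an inertia group at each
$l\in S$,
\smallskip

\noindent and that (A1) holds for all the characters $\xi\chi$ of Theorem
\ref{small}. Condition $(*)$ implies (A2). So every pair $(\xi\chi,S)$ is admissible
over $L$, and $(L,f_L)$ satisfies the standing assumptions of Section \ref{s:forms}.

Let $\mathcal W$ be the finite set consisting of the following $G_\Q$-modules.
\begin{itemize}
\item $V=\Ind_F^\Q(\bar\rho\otimes\tau\otimes\kappa^j\bar\epsilon^i\bar\chi^{-1})$,
with $\tau$ an irreducible $\F$-representation of $\Gal(M/F)$. Here $V^+$ is induced
from $\bar\rho^+$, and $e=1$.
\item $V=\tau\otimes\bar\chi''^{-2}$, with $\tau$ an irreducible $\F$-representation
of $\Gal(M_1/\Q)$. Here $V^+=0$ and $e=2$.
\end{itemize}
Each $V$ is absolutely irreducible. In the first case the inducing module is so by
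hypothesis 1. Moreover an inertia element at $l^\dagger$ acts, up to a scalar, by
$-1$ on it and by $1$ on its other conjugates. In both cases $G_{M_1}$ acts on $V$ by
the scalar $\bar\chi''^{-e}$. Since $\bar\rho$ is odd,
$\dim V^+\le\dim H^0(\mathbb R,V)$.

\begin{prop}\label{kill}
There is $s\ge0$ such that for every $D$ there is $t$ with the following property.
For infinitely many $\nu$ there are distinct primes $l_0,\dots,l_s\notin S$, split
completely in $M_1$, and homomorphisms $a_i:G_\Q\to\Z/p^\nu$ ramified exactly at
$l_i$, such that:
\begin{enumerate}
\item $\chi''(l_0)^2\ne1$; and for $i\ge1$ we have $\chi''(l_i)=1$,
$p\nmid a_0(l_i)$ and $p^D\mid a_i$;
\item for $a=\sum a_i$ and $\Sigma=S\cup\{l_0,\dots,l_s\}$, the element $X^t$ kills
$\Sel^\Sigma(\Q,V\otimes\Lambda_r(\Psi^{-e}))$ for all $V\in\mathcal W$ and
$r\le p^\nu$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $V^*$ be the Cartier dual of $V$, with $V^{*+}=(V^+)^\perp$. Put
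$H=\Sel^S(\Q,V)$ and $H^*=\Sel^S(\Q,V^*)$. By $(*)$, the local cohomology of $V$
vanishes at every $l\in S$, and $H^0$ and $H^2$ vanish at $p$ for all subquotients.
The Greenberg--Wiles formula \cite[\S2.3]{DDT} gives
$$\dim H-\dim H^*=\dim V^+-\dim H^0(\mathbb R,V)\le0 .$$

\emph{Step 1: the primes.} Let $M_2$ be the field cut out by $\chi''$ over
$M_1(\mu_{p^\nu})$. There is $z\in\Gal(M_2/M_1(\mu_{p^\nu}))$ with $\chi''(z)^4\ne1$.
It is central in $\Gal(M_2/\Q)$, and it acts on $V$ and $V^*$ by distinct
non-trivial scalars. Hence $V\not\cong V^*$, and restriction to $G_{M_2}$ is
injective on $H$ and $H^*$.

Choose $l_0$ with Frobenius $z$. The local cohomology of $V$ at $l_0$ vanishes. For a
prime $l_i\equiv1\bmod p^\nu$ we write $\log_i$ for a surjection $G_\Q\to\Z/p^\nu$
of conductor $l_i$.

Evaluation defines a homomorphism $G_{M_2}\to\Hom(H,V)\oplus\Hom(H^*,V^*)$. Its image
spans the target, by the above and the absolute irreducibility of $V$ and $V^*$. As
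$p$ is odd, no non-zero quadratic form vanishes on an additive subgroup that spans.
So the pairings $(x,x^*)\mapsto\langle x(g),x^*(g)\rangle$, for $g\in G_{M_2}$, span
all bilinear forms on $H\times H^*$. The field cut out by these classes is unramified
at $l_0$, so we may also require $\log_0(g)=1$.

By Chebotarev's theorem there are primes $l_1,\dots,l_s$ with Frobenius elements
$\phi_i\in G_{M_2}$ such that $\log_0(\phi_i)=1$, and such that the pairings attached
to the $\phi_i$ span for every $V$. We may take $s=\sum_V\dim H\dim H^*$, which is
independent of $\nu$.

\emph{Step 2: a first order twist.} Fix $V$ and extend scalars to $\overline\F_p$.
For $y,u_i\in\overline\F_p$ put $\alpha=\log_0+y\sum_{i\ge1}u_i\log_i$. Let
$V_\alpha$ be the twist of $V[X]/(X^2)$ by $(1+X\alpha)^{-e}$. If
$x\in\Sel^\Sigma(\Q,V)$ lifts to $V_\alpha$, then $\alpha\cup x=0$. For $i\ge1$ the
decomposition group at $l_i$ acts trivially on $V$ and on $\mu_p$. If $\tau_i$
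generates tame inertia there, we obtain
\begin{equation}\label{cup}
\alpha(\phi_i)\,x(\tau_i)=\alpha(\tau_i)\,x(\phi_i)\qquad(1\le i\le s).
\end{equation}
Suppose that this linear system has a non-zero solution for every $y$. Then it has a
polynomial solution $x_0+yx_1+\cdots$ with $x_0\ne0$. The constant terms give
$x_0(\tau_i)=0$, so $x_0\in H$. The linear terms give
$x_1(\tau_i)=u_i\log_i(\tau_i)x_0(\phi_i)$. Global reciprocity for $x_1$ now yields
$$\sum_ib_iu_i\langle x_0(\phi_i),x^*(\phi_i)\rangle=0\qquad(x^*\in H^*),$$
with non-zero constants $b_i$ independent of the $u_i$. Since $\dim H\le\dim H^*$,
Step 1 lets us choose the $u_i$ so that this forces $x_0=0$. With this choice there is
a $y$ for which \eqref{cup} has only the zero solution. Then $X$ kills
$\Sel^\Sigma(\Q,V_\alpha)$.

\emph{Step 3: passing to the limit.} Let $A=\F[X_0,\dots,X_s]/(X_i^{p^\nu})$ and
$\boldsymbol\Psi=\prod_i(1+X_i)^{\log_i}$. The functor
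$Y\mapsto\Sel^\Sigma(\Q,V\otimes Y(\boldsymbol\Psi^{-e}))$ on finite $A$-modules is
left exact, since $H^0(\Q,V)=H^0(\Q_p,V/V^+)=0$. It is therefore of the form
$\Hom_A(\mathcal X,Y)$ for a finite $A$-module $\mathcal X$.

Specialize $A$ to $\overline\F_p[X]/(X^{p^\nu})$ by $X_0\mapsto X$ and
$X_i\mapsto yu_iX$. By Step 2 and Nakayama's lemma, $\mathcal X$ becomes a vector
space killed by $X$. Its dimension is
$g=\dim\Sel^\Sigma(\Q,V)\le\dim H+s\dim V$. So for large $\nu$ the Fitting ideal of
$\mathcal X$ contains an element with a non-zero term of degree at most $g$.
Multiplying over $V\in\mathcal W$, we get a polynomial $P_\nu$ that kills all the
modules $\mathcal X$ and has a non-zero term of bounded degree.

Along a subsequence, the $P_\nu$ converge to some $P\ne0$ in $\F[[X_0,\dots,X_s]]$.
A non-zero series is divisible by $X_i-X_0^{p^j}$ for only finitely many $j$. So we
can choose $j_1,\dots,j_s\ge D$ in turn such that
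$P(X,X^{p^{j_1}},\dots,X^{p^{j_s}})\ne0$. Let $t$ be the order of this series. For
large $\nu$ in the subsequence, the same specialization of $P_\nu$ is a unit times
$X^t$. Put $a_0=\log_0$ and $a_i=p^{j_i}\log_i$.
\end{proof}

\section{Periods and valuations of twists}\label{s:end}

\begin{proof}[Proof of Theorem \ref{small}]
We keep the choices of \S\ref{ss:twist}. For each of the finitely many pairs
$(L,\xi)$, apply Theorem \ref{top} to $(f_L,\xi\chi)$. This gives an integer $N$, and
we fix a form $f^*$ over $L$ with $k^*\ge4N$. Let $s$ be as in Proposition
\ref{kill}, and choose $D$ with $p^D>s[L:\Q](N+3)$ for all the pairs. For the
resulting $\nu$ and $a=\sum a_i$ put
$$\psi_0=\zeta^{a_0},\qquad\chi_\nu=\chi\zeta^a,\qquad
\Sigma_\nu=S\cup\{l_0,\dots,l_s\}.$$

Fix $(L,\xi)$ and let $\nu$ be large. We have $\mu_N(\xi\chi,S)=0$. Apply
Proposition \ref{tower}(3) to the twist by $\psi_0$. Modulo $\varpi$, the factor $P$
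is a product of powers of $1-\chi''(l_0)$ and $1-\chi''(l_0)^2$, so it is a unit.
Hence $\mu_N(\xi\chi\psi_0,S\cup\{l_0\})=0$.

Apply it again to pass to $\xi\chi_\nu$, with $x=\zeta^{p^D}-1$. This time
$$P\equiv\prod_{i=1}^s\Big((1-\psi_0(l_i))^4(1-\psi_0(l_i)^2)^{N-1}\Big)^{[L:\Q]}
\bmod\varpi .$$
So $v_p(P)=s[L:\Q](N+3)\varepsilon_\nu<p^D\varepsilon_\nu=v_p(x)$, and
$\mu_N(\xi\chi_\nu,\Sigma_\nu)\le p^D\varepsilon_\nu$.

Let $W$ be one of the modules \eqref{modules} for the field $LK_0$ and the character
$\xi\chi$. Its induction to $\Q$ has a filtration, compatible with the local
conditions, whose graded pieces lie in $\mathcal W$. By Shapiro's lemma, left
exactness and Proposition \ref{kill}, a fixed power of $X$ kills the Selmer groups in
Theorem \ref{descent}. Applying that theorem for $n=N,\dots,2$, and then Proposition
\ref{tower}(2), we obtain
$$v_p(\cL^{\Sigma_\nu}(f^*,\xi\chi_\nu))\le\mu_1(\xi\chi_\nu,\Sigma_\nu)
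\le C'\varepsilon_\nu,$$
with $C'$ independent of $\nu$. Once $C'\varepsilon_\nu<v_p(\varpi)$, Proposition
\ref{RS} gives $0\le v_p(\cL^{\Sigma_\nu}(f_L,\xi\chi_\nu))\le C'\varepsilon_\nu$.
Since $\varepsilon_\nu\to0$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $G=\Gal(M/F)$ and $h(L)=v_p(\Om_{f_L})$. Suppose that
$\sum_in_i\Ind_{L_i}^F\xi_i=0$ as a virtual character of $G$, where $n_i\in\Z$ and
the forms $f_{L_i}$ exist. Then $\sum n_i[L_i:F]=0$. Comparing Euler products, and
using that the values are non-zero for large $\nu$, we get
$$\prod_i\big(\cL^{\Sigma_\nu}(f_{L_i},\xi_i\chi_\nu)\,\Om_{f_{L_i}}\big)^{n_i}=1 .$$
Take valuations and let $\nu\to\infty$. Theorem \ref{small} gives
\begin{equation}\label{artin}\sum_in_ih(L_i)=0 .\end{equation}

If $C\subseteq G$ is cyclic, then $f_{M^C}$ exists by descent from $M$
\cite[\S1]{BGHT}. The regular representation of $C$ is the sum of its characters, so
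\eqref{artin} gives $h(M)=\#C\cdot h(M^C)$.

Let $L$ be $F$ or $F'$. By Artin's induction theorem
$\Ind_L^F1=\sum_Cr_C\Ind_{M^C}^F1$, with $C$ cyclic and $r_C\in\Q$. Hence
$$h(L)=\sum_Cr_C\frac{h(M)}{\#C}=[L:F]\,\frac{h(M)}{\#G}.$$
Therefore $h(F')=[F':F]\,h(F)$.
\end{proof}

We end with the case $F'=F$ of Theorem \ref{small}. With Proposition \ref{RS} it
shows that the canonical period is the optimal period for the twisted $L$-values.

\begin{cor}
Let $p\ge5$ be unramified in $F$. Let $f$ be ordinary of level prime to $p$, with
$\bar\rho$ absolutely irreducible, and assume \textup{(PO)}. For $K_0,S,c$ chosen as
in \S\ref{ss:twist}, the infimum of $v_p(\cL^\Sigma(f,\chi))$ over all admissible
pairs $(\chi,\Sigma)$ is $0$.
\end{cor}

Ordinarity is used in Proposition \ref{hida}, to reach weights larger than the height
of the tower, and in Theorem \ref{descent}, to control the Selmer classes at $p$. We
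do not know how to replace either step at a non-ordinary prime.

\end{document}
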